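\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\simq}{\sim_{\mathbb{Q}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Semi-positivity on Calabi--Yau pairs]
{Semi-positivity of nef line bundles on purely log terminal Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
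We show that every nef line bundle on a projective purely log terminal Calabi--Yau pair admits a smooth Hermitian metric with semi-positive curvature. In particular, a projective manifold of any dimension which has a smooth nef anti-canonical divisor carries a K\"ahler metric with non-negative Ricci curvature. The metrics are glued from holomorphic sections, twisted by unitary flat line bundles, on neighborhoods of the boundary in several birational models.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Hermitian metrics on nef line bundles. Let $X$ be a normal complex projective variety. A line bundle on $X$ is \emph{nef} if its degree on every curve is non-negative. It is \emph{semi-positive} if it has a $C^\infty$ Hermitian metric with plurisubharmonic local weights. The second property implies the first. The converse fails, as Demailly, Peternell and Schneider showed on a ruled surface over an elliptic curve \cite[Example 1.7]{DPS1}.

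The main test case has been the anti-canonical bundle of the blow-up of $\PP^2$ at nine points of a cubic. Let $N$ be the normal bundle of the strict transform of the cubic. For a smooth cubic, the question of semi-positivity was raised in \cite{DPS2}. The works of Arnol'd, Ueda and Brunella answer it affirmatively when $N$ is Diophantine \cite{Ar}, \cite{U}, \cite{B}. Koike removed this condition when the holonomy of $N$ has rank one. He also proved that, for a cycle of rational curves with $N$ numerically trivial, semi-positivity holds exactly when $N$ is unitary flat \cite[Theorems 1.2, 1.3]{K3}. Recently, Chen, Filip, Sun, Tosatti and Zhang settled the case of all smooth cubics \cite{CFSTZ}. Koike and Takakura then proved a linearization theorem without arithmetic conditions for hypersurfaces and complete intersections with flat normal bundle in compact K\"ahler manifolds \cite{KT}.

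The nine point blow-up with its cubic is an instance of a \emph{Calabi--Yau pair}: a projective log canonical pair $(X,\Delta)$, where $\Delta\geq0$ has rational coefficients and $K_X+\Delta\simq0$. This suggests the following.

\begin{problem}\label{prob}
On which Calabi--Yau pairs is every nef line bundle semi-positive?
\end{problem}

For klt pairs there is an algebraic answer. The generalised abundance conjecture of Lazi\'c and Peternell \cite{LP}, proved in \cite{O1}, says in this case that nef line bundles are numerically equivalent to semi-ample ones. This fails as soon as $\Delta$ has a component with coefficient one, as the nine point blow-up shows. Our main result is that the metric statement survives. Recall that an \emph{lc place} is a prime divisor over $X$ with discrepancy $-1$.

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a Calabi--Yau pair which is purely log terminal (plt), or more generally which has only finitely many lc places. Then every nef line bundle on $X$ is semi-positive.
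\end{theorem}

\begin{corollary}\label{cor:ricci}
Let $X$ be a projective manifold such that $|-K_X|$ has a smooth member, or more generally which underlies a pair as in Theorem \ref{thm:main}. Then the following are equivalent:\\
$(i)$ $K_X^{-1}$ is nef.\\
$(ii)$ $K_X^{-1}$ is semi-positive.\\
$(iii)$ Every K\"ahler class of $X$ contains a metric with non-negative Ricci curvature.
\end{corollary}

Note that neither hypothesis of Theorem \ref{thm:main} can be dropped. A nodal cubic has infinitely many lc places, and it gives Koike's counterexamples when $N$ is not unitary flat \cite{K2}, \cite{K3}. In the example of \cite{DPS1}, the ruled surface and its distinguished section form a plt pair with $-(K_X+\Delta)$ nef.

Let us compare the theorem with what was known beyond the numerically semi-ample case. The results of \cite{K3}, \cite{CFSTZ} and \cite{KT} concern line bundles whose base locus has a flat normal bundle. Zariski's nef and big line bundle on the blow-up at twelve points, together with similar examples with negative normal bundle, was treated in \cite{K1}. Theorem \ref{thm:main} makes no assumption on the dimension, on the numerical dimension, on the existence of sections, or on the normal bundle of the boundary. Its proof uses the recent preprints \cite{O1}, \cite{O2} and \cite{KT}, in the forms stated in \S\ref{sec:review}. Problem \ref{prob} remains open for pairs with infinitely many lc places, where a unitarity condition is necessary.

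We now explain the idea of the proof. Let $L$ be nef and let $Y$ be a component of $\lfloor\Delta\rfloor$. We follow the minimal models of $L-tY$ as $t$ increases, until this divisor becomes numerically semi-ample at the pseudo-effective threshold. We then return to $t=0$. On each model, only a metric on a neighborhood of $Y$ is missing. Its construction depends on the normal bundle of $Y$ along certain abelian varieties which cover $Y$. If this restriction is torsion, a residue computation with the volume form of the pair shows that $L-tY$ is semi-ample for small $t>0$, and the metric is built on an analytic blow-down. If it is not torsion, sections on $Y$ twisted by a flat bundle extend uniquely to the formal neighborhood. Their convergence can be tested at one point, and so it can be tested on the fibers of the last model, where $Y$ is nef.

The paper is organized as follows. In \S2 we introduce piecewise flat metrics and collect the results which we quote. In \S3 we state the precise form of the main result as Theorem \ref{thm:general} and construct the chain of models. In \S4 we prove two results on neighborhoods of a nef boundary. In \S5 we prove Theorem \ref{thm:general}. In \S6 we give examples and deduce the statements above.

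\section{Preliminaries}

Divisors have rational coefficients unless they are called integral or Cartier. We follow \cite{KM} for singularities of pairs. A nef divisor is \emph{abundant} if its Iitaka dimension $\kappa$ equals its numerical dimension $\nu$. A divisor is \emph{torsion} if it is $\mathbb{Q}$-linearly trivial.

Let $Y$ be a normal projective subvariety of $X$. Every $P\in\Pic^0(Y)$ is unitary flat, with holonomy in the image of $H^1(Y,\mathbb{R})$. We write $\widetilde P$ for its flat extension to a neighborhood which deformation retracts onto $Y$.

\subsection{Semi-positivity and piecewise flat metrics}

Let $X$ be normal and projective, and let $L$ be a $\mathbb{Q}$-Cartier divisor. A \emph{weight} $\varphi$ of $L$ is given by a Hermitian metric $e^{-m\varphi}$ on $\OO_X(mL)$. The difference of two weights is a function. We call $\varphi$ \emph{flat} if it is locally the real part of a holomorphic function.

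\begin{definition}
Let $K\subset X$ be compact. An \emph{admissible family} for $L$ along $K$ consists of finitely many open sets $V_a\subset X$ which cover $K$, and flat weights $\varphi_a$ of $L$ defined near $\overline{V_a}$, with the following property: for every $x\in K\cap\partial V_a$ there is $b$ such that $x\in V_b$ and $\varphi_b(x)>\varphi_a(x)$. If such a family exists, we say that $L$ is \emph{piecewise flat along $K$}. When $K=X$ we simply say that $L$ is \emph{piecewise flat}.
\end{definition}

A family which is admissible along $K$ is admissible along a compact neighborhood of $K$. Its \emph{envelope} $\varphi(x):=\max_{a:\,x\in V_a}\varphi_a(x)$ is a continuous plurisubharmonic weight near $K$. Part $(iv)$ below is a version of the gluing used in \cite{B}, \cite{K1} and \cite[\S2.1]{K3}.

\begin{lemma}\label{lem:pf}
$(i)$ A piecewise flat line bundle is semi-positive.\\
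$(ii)$ Let $\pi\colon X'\to X$ be a birational morphism of normal projective varieties. Then $L$ is piecewise flat if and only if $\pi^*L$ is.\\
$(iii)$ Let $Y\subset X$ be a normal subvariety, $P\in\Pic^0(Y)$, and let $\sigma_1,\dots,\sigma_p$ be sections of $\OO_Y(mL)\otimes P$ without common zero. Assume that each $\sigma_j$ extends to a section $s_j$ of $\OO_X(mL)\otimes\widetilde P$ on a neighborhood of $Y\setminus\{\sigma_j=0\}$. Then $L$ is piecewise flat along $Y$.\\
$(iv)$ Let $Y$ be a $\mathbb{Q}$-Cartier prime divisor and $\delta>0$. If $L-\delta Y$ is piecewise flat and $L$ is piecewise flat along $Y$, then $L$ is piecewise flat.
\end{lemma}

\begin{proof}
$(i)$ By compactness there is $\varepsilon>0$ with $\varphi_a\leq\varphi-3\varepsilon$ on $\partial V_a$ for all $a$. Replace the maximum in the definition of $\varphi$ by a regularized maximum of width $\varepsilon$ \cite[I.5.18]{D}.

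$(ii)$ Admissible families pull back. Conversely, take an admissible family for $\pi^*L$, with $\varphi$ and $\varepsilon$ as above. Define $\psi_a:=\max\{\varphi_a,\varphi-2\varepsilon\}$ on $V_a$ and $\psi_a:=\varphi-2\varepsilon$ elsewhere. The weights $\varphi$ and $\psi_a$ are continuous and plurisubharmonic. In local frames of $L$ they are therefore constant on the fibers of $\pi$, so they descend to continuous weights on $X$.

Let $F$ be a fiber contained in $\{\psi_a>\varphi-2\varepsilon\}$. Near each point of $F$, the weight $\psi_a=\varphi_a$ is the real part of a unique holomorphic germ which is real on $F$. These germs glue near $F$, and they descend because $X$ is normal. Thus $\psi_a$ is flat on $\{\psi_a>\varphi-2\varepsilon\}\subset X$. The sets $\{\psi_a>\varphi-\varepsilon\}$ with the weights $\psi_a$ form an admissible family.

$(iii)$ Take $\varphi_j:=\frac1m\log|s_j|^2$, and let $V_j$ be a small neighborhood in $X$ of the compact set $\{x\in Y: |\sigma_j(x)|=\max_i|\sigma_i(x)|\}$.

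$(iv)$ Let $(V_a,\varphi_a)$ be admissible for $L$ along the closure of a neighborhood $U$ of $Y$, with envelope $\varphi$. Let $(W_b,\psi_b)$ be admissible for $L-\delta Y$, with envelope $\psi$. Let $\log|s_Y|^2$ be the singular weight of $Y$ given by its canonical section, and put $\chi:=\delta\log|s_Y|^2+C$. Choose the constant $C$ so that $\psi+\chi>\varphi$ on $\partial U$. Then choose a neighborhood $U'\Subset U$ of $Y$ such that $\psi+\chi<\varphi$ on $\overline{U'}$. The pairs $(V_a\cap U,\varphi_a)$ and $(W_b\setminus\overline{U'},\psi_b+\chi)$ form an admissible family along $X$.
\end{proof}

A numerically trivial divisor on a projective manifold has a flat weight. By $(ii)$, piecewise flatness therefore depends only on the numerical class. By $(iii)$ with $Y=X$, it holds for semi-ample divisors.

\subsection{Short review of the results which we use}\label{sec:review}

\begin{theorem}[\cite{O1}]\label{thm:klt}
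On a klt Calabi--Yau pair, every nef $\mathbb{Q}$-Cartier divisor is numerically equivalent to a semi-ample divisor.
\end{theorem}

\begin{theorem}\label{thm:mmp}
Let $(X,B)$ be a projective $\mathbb{Q}$-factorial plt pair and $M$ a nef divisor.\\
$(i)$ Some $(K_X+B+M)$-MMP ends with a minimal model or a Mori fiber space.\\
$(ii)$ If $K_X+B+M$ is nef, then the scaling numbers of any $(K_X+B)$-MMP with scaling of $M$ take only finitely many values.
\end{theorem}

These assertions are \cite[Theorem A]{TX} and \cite[Theorem 4.1]{HL}, once minimal models are known to exist for NQC log canonical generalized pairs. The latter follows from \cite{O2} by \cite[Theorem B]{TX}. (The relative minimal models required there are obtained from absolute ones by compactifying and adding a sufficiently ample divisor from the base.)

\begin{theorem}[{\cite[Corollary 1.2]{KT}}]\label{thm:KT}
Let $C$ be a smooth connected curve in a smooth projective surface. Assume that $C$ is of infinite type: it has formal local defining functions whose ratios are constants of modulus one. Then it has holomorphic local defining functions with the same property.
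\end{theorem}

We also need four older results.

\begin{theorem}\label{thm:old}
$(a)$ \emph{(\cite[Theorem 0.1]{Am}, applied repeatedly.)} A klt Calabi--Yau pair has a finite \'etale cover of the form $(V,B_V)\times A$, where $A$ is an abelian variety and $H^1(V,\OO_V)=0$.

$(b)$ \emph{(\cite[Theorem 1.1]{Fn}.)} A nef and abundant divisor on a plt Calabi--Yau pair $(X,\Delta)$ is semi-ample if its restriction to $\lfloor\Delta\rfloor$ is.

$(c)$ \emph{(\cite{Ko}.)} Let $(V,B)$ be a quasi-projective klt pair and $g\colon V\to Z$ a projective surjective morphism. Let $Q$ be an integral divisor with $Q\simq K_V+\Theta+g^*H$, where $0\leq\Theta\leq B$. Then $R^1g_*\OO_V(Q)$ is torsion-free. If $V$ is projective, then $H^1(V,\OO_V(Q))\to H^0(Z,R^1g_*\OO_V(Q))$ is surjective. If moreover $H$ is ample relative to a projective morphism $h\colon Z\to Z'$, then $R^1h_*g_*\OO_V(Q)=0$.

$(d)$ \emph{(\cite[Theorem 2]{Fk}.)} Let $E$ be an effective Cartier divisor on a complex space $X$ and $h\colon E\to Z$ a proper surjective morphism. Assume that $\OO_E(-E)$ is $h$-ample and that $R^1h_*\OO_E(-kE)=0$ for all $k\geq1$. Then $h$ extends to a blow-down $X\to X'\supset Z$, which is an isomorphism from $X\setminus E$ onto $X'\setminus Z$.
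\end{theorem}

The form $(c)$ of Koll\'ar's theorems follows from the case of canonical sheaves in the usual way, by taking a small $\mathbb{Q}$-factorialization, a log resolution and a cyclic cover.

\subsection{Infinitesimal neighborhoods of the boundary}\label{sec:inf}

Let $(X,\Delta)$ be plt of dimension $n$. The components of $\lfloor\Delta\rfloor$ are normal and disjoint. Let $Y$ be one of them, and assume that it is $\mathbb{Q}$-Cartier. Write $(K_X+\Delta)|_Y=K_Y+B_Y$, so that $(Y,B_Y)$ is klt. For $k\in\Z$ we put
\[
N:=Y|_Y,\qquad I_k:=\OO_X(-kY),\qquad \QQ_k:=I_k/I_{k+1}.
\]
The sheaves $I_k$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}. Hence $\QQ_k=\OO_Y(Q_k)$ for an integral divisor $Q_k$ on $Y$.

Near a general point of a prime divisor of $Y$, the pair $(X,Y)$ is analytically isomorphic to
\begin{equation}\label{eq:chart}
(\C^2_{x,y},\{y=0\})/\mu_r\times\C^{n-2},
\end{equation}
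where $\mu_r$ acts faithfully on both $x$ and $y$, and the prime divisor is $\{x=y=0\}$. On the chart $\C^n$, the divisor $\Delta-Y$ cuts out $b\cdot\{x=0\}$ on $\{y=0\}$, with $0\leq b<1$. The coefficient of $B_Y$ is $(r-1+b)/r$, and $\QQ_k$ is generated by $x^jy^k$ for some $0\leq j\leq r-1$. Therefore
\begin{equation}\label{eq:Qk}
Q_k\simq-kN-\Theta_k\quad\text{with}\quad 0\leq\Theta_k\leq B_Y.
\end{equation}
For a Calabi--Yau pair this reads $Q_k\simq K_Y+(B_Y-\Theta_k)-kN$. So Theorem \ref{thm:old} $(c)$ applies to $\QQ_k$ whenever $N$ is a pull-back by $g$.

\section{Main result and a chain of birational models}

The following is the precise form of our main result.

\begin{theorem}\label{thm:general}
Let $(X,\Delta)$ be a $\mathbb{Q}$-factorial plt Calabi--Yau pair. Then every nef divisor $L$ on $X$ is piecewise flat.
\end{theorem}

We may assume that $L$ is not numerically equivalent to a semi-ample divisor. Then $\lfloor\Delta\rfloor\neq0$ by Theorem \ref{thm:klt}, and we fix a component $Y$ of it. In this section we set up the configuration used in the proof.

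\subsection{The models}

\begin{lemma}\label{lem:chain}
After replacing $L$ by a numerically equivalent divisor, there are rational numbers $0=t_0<t_1<\dots<t_{l+1}=c$ and birational contractions $X\dashrightarrow X_i$ $(0\leq i\leq l)$ with the following properties. Here $\Delta_i,Y_i,L_i$ are the push-forwards, and $p_i\colon W\to X_i$ is a common resolution which also dominates $X$.\\
$(i)$ $(X_i,\Delta_i)$ is a $\mathbb{Q}$-factorial plt Calabi--Yau pair, and no component of $\lfloor\Delta\rfloor$ is contracted.\\
$(ii)$ $L_i-tY_i$ is nef for $t\in[t_i,t_{i+1}]$. Its pull-back $\Lambda_t$ to $W$ depends only on $t$, and $\Lambda_0$ is the pull-back of $L$.\\
$(iii)$ The divisors $D_i:=p_i^*Y_i$ satisfy $D_0\leq D_1\leq\dots\leq D_l$.\\
$(iv)$ $L_l-cY_l$ is semi-ample, and $Y_l$ dominates the base of its contraction $f\colon X_l\to T$.
\end{lemma}

\begin{proof}
We run an MMP for $K_X+\Delta-Y\simq-Y$, keeping the same letters on all models. Every contracted ray is positive on $Y$. So neither $Y$ nor a divisor disjoint from $Y$ is contracted. The steps are crepant for $K_X+\Delta$. This gives $(i)$, and the negativity lemma gives $(iii)$.

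Suppose that we have reached a model on which $H:=L-tY$ is nef, where $t\geq0$ is rational. Let $mH$ be Cartier, and let $a>2m\dim X$ be an integer. Run a terminating $(K_X+\Delta-Y+aH)$-MMP by Theorem \ref{thm:mmp} $(i)$. By the bound on the lengths of extremal rays, every step is $H$-trivial, and $mH$ stays Cartier and nef. If we reach a Mori fiber space, we stop and put $c:=t$. Otherwise $L-(t+1/a)Y$ has become nef. We then replace $t$ by the largest $t'$ for which $L-t'Y$ is nef, which is finite and rational, and we repeat. After the first round, this process is an MMP with scaling of a multiple of $L$. It stops by Theorem \ref{thm:mmp} $(ii)$. The models on which $t$ was increased are the $X_i$, and $(ii)$ holds.

On the final Mori fiber space, $L-cY$ is the pull-back of a divisor $G$ on the base $Z$, and $Y\to Z$ is surjective. By Theorem \ref{thm:klt}, the pull-back of $G$ to $Y$ is numerically equivalent to a semi-ample divisor. That divisor descends to the Stein factorization of $Y\to Z$. Taking its norm, we see that $G$ is numerically equivalent to a semi-ample divisor. By the negativity lemma, a numerically trivial divisor on one of our $\mathbb{Q}$-factorial models has the same pull-back as a numerically trivial divisor on any other. So we may change $L$ to obtain $(iv)$. Finally, $c>0$ by our assumption on $L$.
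\end{proof}

Let $\overline Y\subset W$ be the strict transform of $Y$, which we may assume to be smooth. The function $t\mapsto\Lambda_t$ is piecewise linear with slopes $-D_i$. Hence $\Lambda_t-\Lambda_s$ is a non-negative combination of the $D_i$ for $t\leq s$. By $(iii)$, for all $i$ and all $s\in[0,c]$ we also have
\begin{equation}\label{eq:E}
p_i^*(L_i-sY_i)=\Lambda_s+E_{i,s},\qquad E_{i,s}\geq0,\qquad \overline Y\not\subset\operatorname{Supp}E_{i,s}.
\end{equation}
Let $t_l<s<c$ and $t\leq s$, and write $s=\theta t+(1-\theta)c$ with $0<\theta\leq1$. Then \eqref{eq:E} gives
\[
\Lambda_s=\theta\Lambda_t+\theta E_{l,t}+(1-\theta)\Lambda_c .
\]
Since $\Lambda_s$ and $\Lambda_t$ are nef, it follows that
\begin{equation}\label{eq:nu}
\nu(\Lambda_t)\leq\nu(\Lambda_s),\qquad \nu(\Lambda_t|_{\overline Y})\leq\nu(\Lambda_s|_{\overline Y}).
\end{equation}
From now on all parameters $s$ and $t$ are rational.

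\subsection{The torsion case and the non-torsion case}

Fix $i$, and take an \'etale cover $V\times A\to Y_i$ as in Theorem \ref{thm:old} $(a)$. Since $V$ has rational singularities and $H^1(V,\OO_V)=0$, every divisor class on $V\times A$ is the sum of a class from $V$ and a class from $A$.

For $t\in[t_i,t_{i+1}]$, the $A$-component of $(L_i-tY_i)|_{Y_i}$ is nef. Let $A'\subset A$ be the abelian subvariety given by the kernel of its Hermitian form, for $t_i<t<t_{i+1}$. It does not depend on $t$, and the kernels for $L_i$ and for $Y_i$ both contain it. We call the maps $\{v\}\times(a+A')\to Y_i$ the \emph{cosets} of $Y_i$. The restrictions of $L_i$ and $Y_i$ to a coset are numerically trivial, and they do not depend on the coset.

\begin{lemma}\label{lem:dich}
One of the following holds.\\
\emph{(T)} For every $i$ and every $t\in(t_i,t_{i+1})$, the divisor $(L_i-tY_i)|_{Y_i}$ is semi-ample.\\
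\emph{(N)} For every $i$, the restriction of $Y_i$ to its cosets is not torsion.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a general coset of $Y_i$, and let $\overline\Gamma$ be a resolution of $\Gamma\dashrightarrow\overline Y$. Pull \eqref{eq:E} back to $\overline\Gamma$. The left side is numerically trivial, $\Lambda_s$ is nef, and $E_{i,s}$ remains effective. So $E_{i,s}|_{\overline\Gamma}=0$ and $\Lambda_s|_{\overline\Gamma}\equiv0$. As $\Lambda_c$ is semi-ample, its restriction is torsion. Therefore
\[
\Lambda_s|_{\overline\Gamma}\simq(L_i-sY_i)|_{\overline\Gamma}\simq(c-s)Y_i|_{\overline\Gamma}\qquad(0\leq s\leq c).
\]

Suppose that $Y_i|_\Gamma$ is torsion, and let $t\in(t_i,t_{i+1})$. Then a multiple of the $A$-component of $(L_i-tY_i)|_{Y_i}$ comes from an ample divisor on $A/A'$. The $V$-component is semi-ample by Theorem \ref{thm:klt}, because $\Pic^0(V)=0$. So $(L_i-tY_i)|_{Y_i}$ is semi-ample.

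Suppose that $Y_i|_\Gamma$ is not torsion. Then for every $s<c$, no positive multiple of $\Lambda_s|_{\overline Y}$ has a non-zero section, since such a section would vanish on every general $\overline\Gamma$. So the first alternative cannot occur for any other index.
\end{proof}

\section{Two results on neighborhoods of a nef boundary}

In this section we use the notation of \S\ref{sec:inf}, and $X$ is projective.

\subsection{A boundary with semi-ample normal bundle}

\begin{proposition}\label{prop:lift}
Let $(X,\Delta)$ be a plt Calabi--Yau pair, and let $Y$ be a $\mathbb{Q}$-Cartier component of $\lfloor\Delta\rfloor$. If $N$ is semi-ample, then $Y$ is nef and abundant.
\end{proposition}

For torsion $N$, arguments of this kind go back to Miyaoka \cite{M} and Neeman \cite{Ne}. The plan of treating the obstruction as a derivation and then counting sections is borrowed from \cite{O3}. There the adjoint divisor itself is non-zero and supported on the boundary.

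\begin{proof}
Clearly $Y$ is nef. Let $g\colon Y\to Z$ be the contraction defined by $N$, so that $\nu(Y)=\dim Z+1$. We prove the following assertion by induction on $k\geq1$.

\smallskip
$(S_k)$ \emph{For every $j\in\Z$ and every affine open $U\subset Z$, the map $H^0(g^{-1}U,I_j/I_{j+k})\to H^0(g^{-1}U,\QQ_j)$ is surjective.}
\smallskip

This implies the proposition. Indeed, it shows that $g_*(I_{-a}/I_0)$ has a filtration with quotients $g_*\QQ_{-j}$, $1\leq j\leq a$. These quotients have no $H^1$ by Theorem \ref{thm:old} $(c)$. Hence
\[
h^0(X,aY)\geq h^0(I_{-a}/I_0)-h^1(\OO_X)=\sum_{j=1}^ah^0(Y,\QQ_{-j})-h^1(\OO_X),
\]
and the right side grows at least like $a^{\dim Z+1}$.

\smallskip
\emph{Step 1: the obstruction.} The assertion $(S_1)$ is trivial. Assume $(S_k)$. Lift a section of $\QQ_j$ over $g^{-1}U$ to $I_j/I_{j+k}$, and take the obstruction to lifting it to $I_j/I_{j+k+1}$. The result does not depend on the first lift, because by $(S_k)$ all sections of $I_{j+1}/I_{j+k}$ lift to $I_{j+1}/I_{j+k+1}$. We obtain $\C$-linear maps
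\[
\delta\colon g_*\QQ_j\to R^1g_*\QQ_{j+k},\qquad \delta(qq')=q\,\delta q'+q'\,\delta q.
\]
We must show that $\delta=0$. The targets are torsion-free by Theorem \ref{thm:old} $(c)$, so it is enough to check this over a dense open subset of $Z$.

Choose $m$ such that $m(K_X+\Delta)\sim0$, the divisor $mY$ is Cartier, and $\QQ_{-m}$ is the pull-back of a very ample line bundle on $Z$. It suffices to prove $\delta\sigma=0$ for a general $\sigma\in H^0(Y,\QQ_{-m})$. Indeed, $\delta$ then vanishes on all such $\sigma$, and hence on $\OO_Z$. For a non-zero local section $q$ of $g_*\QQ_j$, the product $q^m\sigma^j$ is a rational function on $Z$. Thus $q^{m-1}\sigma^j\delta q=0$, and multiplying by $q$ shows that $\delta q=0$ generically.

Put $C:=\{\sigma=0\}$ and $Y^\circ:=Y\setminus C$. The pair $(Y,B_Y+C)$ is log canonical by Bertini's theorem, and $Y^\circ$ is the preimage of an affine open set. By $(S_k)$, there are local generators $\sigma_\alpha$ of $I_{-m}$ along $Y^\circ$ which lift $\sigma$ and satisfy
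\[
\sigma_\alpha/\sigma_\beta=1+u_{\alpha\beta},\qquad u_{\alpha\beta}\in I_k.
\]
The class $u\in H^1(Y^\circ,\QQ_k)$ of $(u_{\alpha\beta})$ is $\delta\sigma/\sigma$. We shall show that $u=0$.

\smallskip
\emph{Step 2: a residue computation.} Let $Y^*$ be obtained from $Y^\circ$ by removing $\operatorname{Supp}(\Delta-Y)$ and a closed subset of codimension at least two, so that $X$ has charts \eqref{eq:chart} along $Y^*$. Let $\Omega^m$ be a generator of $\OO_X(m(K_X+\Delta))$. On the charts, take the $m$-th roots $w$ of $\sigma^{-1}$, which are frames of the conormal bundle of $\{y=0\}$, and the $m$-th roots of the residue of $\Omega^m$. This defines a finite cover $\widetilde Y\to Y^*$, possibly disconnected, with group $G=\mu_m\times\mu_m$. It is smooth, because $\mu_r$ acts freely on the choices of $w$.

The cover is \'etale over the charts. So it extends to a cover of a neighborhood of $Y^*$ by a complex manifold, which contains $\widetilde Y$ as a smooth hypersurface. On this manifold $\Omega$ is an $n$-form with a simple pole along $\widetilde Y$, and the $w_\alpha:=\sigma_\alpha^{-1/m}$ are local defining functions with leading term $w$. Modulo holomorphic forms,
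\begin{equation}\label{eq:res}
w_\alpha^{-k}\Omega-w_\beta^{-k}\Omega\equiv\frac km\,u_{\alpha\beta}w_\beta^{-k}\Omega .
\end{equation}
The right side has a logarithmic pole. The inclusion of complexes
\[
\Omega^\bullet_{\widetilde Y}[-1]\cong\Omega^\bullet(\log\widetilde Y)/\Omega^\bullet\hookrightarrow\Omega^\bullet(*\widetilde Y)/\Omega^\bullet
\]
is a quasi-isomorphism, and the forms $w_\alpha^{-k}\Omega$ are closed since they have top degree. So \eqref{eq:res} shows that
\begin{equation}\label{eq:exact}
u\,w^{-k}\Res\Omega\in H^1(\widetilde Y,\Omega^{n-1}_{\widetilde Y})\quad\text{maps to zero in}\quad H^n(\widetilde Y,\C).
\end{equation}

\smallskip
\emph{Step 3: compactification.} Let $\widehat Y$ be a $G$-equivariant smooth projective compactification of $\widetilde Y$, with simple normal crossing boundary $R$ and a morphism $\rho\colon\widehat Y\to Y$. We claim that $q\mapsto q\,w^{m-k}\Res\Omega$ defines a map
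\[
\iota\colon\QQ_{k-m}\to\rho_*\OO_{\widehat Y}(K_{\widehat Y}+R),
\]
and that over $Y^\circ$ this map is an isomorphism onto a $G$-eigensheaf.

The form $\iota(q)$ is holomorphic on $\widetilde Y$. Its $m$-th power $q^m\sigma^{k-m}\Res\Omega^m$ is a local section of $\OO_Y(m(K_Y+B_Y+C))$. Since this pair is log canonical, $\iota(q)$ has at most simple poles along $R$. So $\iota$ is well defined.

The eigensheaf is torsion-free of rank one and $\QQ_{k-m}$ is reflexive. It therefore suffices to check surjectivity along each prime divisor of $Y^\circ$. In the notation of \eqref{eq:chart}, $z=x^r$ is a local equation of this divisor. The image of a generator is a unit times $z^\gamma\,dz/z$, wedged with the differentials of the remaining coordinates, where
\[
\gamma=(j+1-b)/r\in(0,1].
\]
After division by $z$, this form is no longer holomorphic on $\widehat Y$. If $b=0$, this excludes it from the eigensheaf, because $R$ has no component dominating the divisor. If $b>0$, then $\gamma<1$, and the pole is worse than logarithmic. This proves the claim.

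\smallskip
\emph{Step 4: conclusion.} By Theorem \ref{thm:old} $(c)$, $\delta\sigma$ is the image of a class $\xi\in H^1(Y,\QQ_{k-m})$, and $\xi|_{Y^\circ}=\sigma u$. Both maps
\[
H^1(Y,\rho_*\OO(K_{\widehat Y}+R))\to H^1(\widehat Y,\OO(K_{\widehat Y}+R))\to H^n(\widetilde Y,\C)
\]
are injective. For the first this is the Leray spectral sequence, and for the second it is the degeneration of the logarithmic Hodge spectral sequence \cite[3.2.13]{De}. So $\iota\xi=0$ by \eqref{eq:exact}. Since $\iota$ is split injective over $Y^\circ$, we get $u=0$.
\end{proof}

\subsection{A boundary with non-torsion normal bundle}

Let $Y$ be a normal $\mathbb{Q}$-Cartier prime divisor on a normal projective variety $X$. Let $M$ be the tensor product of a line bundle on $X$ and a flat extension $\widetilde P$. A \emph{formal section} of $M$ is an element $\widehat s\in\varprojlim_kH^0(M/I_kM)$. We say that it \emph{converges} if it comes from a holomorphic section on a neighborhood of $Y$.

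Part $(i)$ of the next lemma is a case of a theorem of Izumi \cite{I}, for which we include a short proof. Slicing combined with Baire's theorem is also used in \cite[\S3]{KT}.

\begin{lemma}\label{lem:izumi}
A formal section $\widehat s$ converges in each of the following cases.\\
$(i)$ It converges near one point of $Y$.\\
$(ii)$ There is a rational map $X\dashrightarrow T$, dominant on $Y$, such that for general $x\in Y$ the restriction of $\widehat s$ to the fiber through $x$ converges near $x$.
\end{lemma}

\begin{proof}
$(i)$ Pull $\widehat s$ back to a log resolution. The preimage of $Y$ is connected, and holomorphic sections near it descend to $X$. It is therefore enough to show the following for each smooth component $E$ of the preimage: if $\widehat s$ converges near one point of $E$, then it converges near any given $p\in E$.

Choose a rational frame of the algebraic factor of $M$ which is regular at $p$. This turns $\widehat s$ into a formal meromorphic section $\widehat f$ of $\widetilde P$. Choose a rational vector field $v$ which is regular and transverse to $E$ at $p$. Let $H\not\ni p$ be an effective divisor which bounds the poles of $\widehat f$ and of $v$. Using the flat connection, put
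\[
f_k:=\tfrac1{k!}(v^k\widehat f\,)|_E\in H^0(E,\OO_E((2k+1)H)\otimes\widetilde P).
\]
Fix a smooth metric on $\OO(H)$. By the hypothesis and Cauchy's inequality along the flow of $v$, we have $|f_k|\leq C^{k+1}$ on some non-empty open set $O\subset E$. The functions $\frac1{2k+1}\log|f_k|^2$ are $\omega$-plurisubharmonic for one fixed K\"ahler form $\omega$ on $E$. For such functions, $\sup_E-\sup_O$ is uniformly bounded, by the compactness of normalized $\omega$-plurisubharmonic functions in $L^1$. Hence $|f_k|\leq C_1^{k+1}$ on $E$. In coordinates at $p$ with $E=\{y=0\}$ and $v=\partial/\partial y$, we have $\widehat f=\sum f_ky^k$, and this series converges.

$(ii)$ Near a general point of $Y$, choose coordinates $(z,y)$ such that $Y=\{y=0\}$ and the map depends only on $z$. Write $\widehat s=\sum s_k(z)y^k$. The closed sets $\{z:|s_k(z)|\leq C^{k+1}\text{ for all }k\}$, $C=1,2,\dots$, cover a ball. One of them has an interior point, and $(i)$ applies.
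\end{proof}

\begin{proposition}\label{prop:conv}
Let $(X,\Delta)$ be plt, and let $Y$ be a nef $\mathbb{Q}$-Cartier component of $\lfloor\Delta\rfloor$ such that $N$ is not torsion. Let $aY$ be Cartier, $a>0$, and let $P\in\Pic^0(Y)$. Then every formal section $\widehat s$ of $\OO_X(aY)\otimes\widetilde P$ with $\widehat s|_Y\neq0$ converges.
\end{proposition}

\begin{proof}
Let $\widehat f$ be the quotient of $\widehat s$ by the canonical section of $\OO_X(aY)$.

\smallskip
\emph{The case $N\not\equiv0$.} We use Hartshorne's count of formal sections \cite[\S6]{H}. Take algebraic local coordinates $(z,y)$ at a general point of $Y=\{y=0\}$, and regard $v=\partial/\partial y$ as a rational vector field. Choose a very ample divisor $H$ such that $\widehat f$ and $v\widehat f$ are formal sections of $\OO_X(H)\otimes\widetilde P$.

We have $N\cdot H^{n-2}>0$. By \eqref{eq:Qk}, the sheaf $\QQ_k(2jH)\otimes P^j$ has degree at most $Cj$ for all $k\geq0$, and negative degree for $k>Cj$. A non-zero section of it vanishes to order at most $Cj$ at a smooth point of $Y$, so it has $O(j^{n-1})$ independent sections. Hence the space of formal sections of $\OO_X(2jH)\otimes\widetilde P^j$ has dimension $O(j^n)$.

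This space contains all sums
\[
\sum_{i=0}^jh_i\,\widehat f^{\,j-i}(v\widehat f\,)^i,\qquad h_i\in H^0(X,\OO_X(jH)),
\]
and the number of parameters here grows like $j^{n+1}$. So a non-trivial sum vanishes, and $v\widehat f/\widehat f$ is algebraic over $\C(X)$. Write $\widehat f=y^{-a}\widehat e$, where $\widehat e$ is a formal unit at the chosen point. The power series $\partial_y\widehat e/\widehat e$ is algebraic, hence convergent. As $\widehat e(z,0)$ is holomorphic, $\widehat e$ converges. Now apply Lemma \ref{lem:izumi} $(i)$.

\smallskip
\emph{The case $N\equiv0$.} Here $\widehat s$ has no zero on $Y$. Cutting by general very ample divisors preserves the plt property. By the Lefschetz theorem, $N$ stays non-torsion until $Y$ has become a curve. By Lemma \ref{lem:izumi} $(ii)$ we may therefore assume that $X$ is a surface.

Choose an ample Cartier divisor $H$ and $r>0$ such that $r(H+Y)$ is a very ample Cartier divisor. A general member of $|r(H+Y)|$ defines a cyclic cover $\operatorname{Spec}\bigoplus_{i=0}^{r-1}\OO_X(-i(H+Y))$. Over the singular points on $Y$, this cover is a disjoint union of the charts $\C^2$ of \eqref{eq:chart}. Thus the preimage of $Y$ is a smooth curve in the smooth locus. Resolve the remaining singularities, and let $C$ be a component of this curve.

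The local $a$-th roots of $1/\widehat f$ show that $C$ is of infinite type. Theorem \ref{thm:KT} gives holomorphic defining functions $w_\alpha$ of $C$ with unitary constant ratios. Then $(w_\alpha^a\widehat f\,)$ is a formal section of a unitary flat line bundle, without zeros on $C$. So this flat bundle is trivial. The section is constant, since $H^0(C,N_C^{-k})=0$ for $k\geq1$. Hence $\widehat f$ converges along $C$. The cover is \'etale at a general point of $C$, and Lemma \ref{lem:izumi} $(i)$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}

We return to the configuration of \S3. By Lemma \ref{lem:pf} $(ii)$, it is enough to show that $\Lambda_0$ is piecewise flat.

Let $X_\tau$ be a general fiber of $f\colon X_l\to T$, and put $Y_\tau:=Y_l|_{X_\tau}\neq0$. With the restricted boundary, $X_\tau$ is a plt Calabi--Yau pair, and
\begin{equation}\label{eq:fiber}
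(L_l-tY_l)|_{X_\tau}\simq(c-t)Y_\tau .
\end{equation}
In particular $Y_\tau$ is nef. Its components are disjoint, so each of them is $\mathbb{Q}$-Cartier and nef. We treat the two cases of Lemma \ref{lem:dich} separately.

\subsection{The torsion case}

\subsubsection{Semi-ampleness of $L_0-tY_0$ for $0<t<t_1$}

Choose $s\in(t_l,c)$ with $s\geq t$. By (T) and \eqref{eq:fiber}, the divisor $Y_\tau|_{Y_\tau}$ is semi-ample. Proposition \ref{prop:lift}, applied to each component, shows that $Y_\tau$ is abundant. Now $L_l-sY_l$ is the sum of $(c-s)Y_l$ and the pull-back of an ample divisor on $T$. Therefore
\[
\kappa(\Lambda_t)\geq\kappa(\Lambda_s)=\dim T+\kappa(Y_\tau)=\dim T+\nu(Y_\tau)\geq\nu(\Lambda_s)\geq\nu(\Lambda_t).
\]
The last two inequalities are the easy addition formula for $\nu$ \cite[V.2.7]{Na} and \eqref{eq:nu}. So $L_0-tY_0$ is abundant.

It is semi-ample on $Y_0$ by (T). The strict transform in $W$ of any other component of $\lfloor\Delta_0\rfloor$ is disjoint from all $D_i$, so $\Lambda_t$ and $\Lambda_c$ have the same restriction to it. Thus $L_0-tY_0$ is semi-ample on $\lfloor\Delta_0\rfloor$. By Theorem \ref{thm:old} $(b)$, it is semi-ample.

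\subsubsection{Construction of the metric near the boundary}

Drop the index $0$. By Lemma \ref{lem:pf} $(iv)$, it remains to show that $L$ is piecewise flat along $Y$.

The divisors $L-tY$, $0<t<t_1$, have degree zero on the same curves. So they define the same contraction $\phi\colon X\to X'$. Hence $L\simq\phi^*L'$ for some $L'$, and $eY=\phi^*E$ for some $e>0$ and some effective Cartier divisor $E$. Put $Y':=\phi(Y)$ and $J_k:=\phi_*I_k$. The pair $(X,\Delta-Y)$ is klt near $Y=\phi^{-1}(Y')$. By Theorem \ref{thm:old} $(c)$, the sheaves $R^1\phi_*I_k$ are torsion-free near $Y'$. It follows that
\[
J_k/J_{k+1}=\phi_*\QQ_k .
\]
In particular $\OO_{Y'}=\phi_*\OO_Y$, and $Y'$ is normal.

Apply Theorem \ref{thm:klt} to $L|_Y$. The resulting contraction factors through a contraction $h\colon Y'\to Z$. We obtain $m>0$, a very ample line bundle $H$ on $Z$, and $P\in\Pic^0(Y')$ such that
\[
M:=\OO_{X'}(mL')\otimes\widetilde P\quad\text{satisfies}\quad M|_{Y'}\cong h^*H .
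\]
Since $L'-(t/e)E$ is ample, $-E$ is $h$-ample. Theorem \ref{thm:old} $(c)$ gives
\begin{equation}\label{eq:van}
R^1h_*(J_k/J_{k+1})=0\qquad(k\geq1).
\end{equation}
Hence $h_*\OO_E$ is a successive square-zero extension of $\OO_Z$ by coherent sheaves, and it defines a thickening $Z_E$ of $Z$. As $J_{ke}=\OO_{X'}(-kE)$, Theorem \ref{thm:old} $(d)$ applies to $E\to Z_E$. We get a blow-down $\pi\colon X'\to X''$ onto a complex space which contains $Z$.

By \eqref{eq:van} and the theorem on formal functions, $R^1\pi_*(J_1\otimes M)=0$ near $Z$. So $\pi_*M\to H$ is surjective. Let $\sigma_1,\dots,\sigma_p$ be a basis of $H^0(Z,H)$. Each $Z\setminus\{\sigma_j=0\}$ is Stein, and so has arbitrarily small Stein neighborhoods in $X''$ \cite{S}. On such a neighborhood, $\sigma_j$ lifts to $\pi_*M$. By Lemma \ref{lem:pf} $(iii)$, $L'$ is piecewise flat along $Y'$. Pulling back by $\phi$ completes the proof in case (T).

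\subsection{The non-torsion case}

Fix $i$ and $t\in[t_i,t_{i+1})$. By Theorem \ref{thm:klt}, for every sufficiently divisible $m$ there is $P\in\Pic^0(Y_i)$ such that
\[
M:=\OO_{X_i}(m(L_i-tY_i))\otimes\widetilde P
\]
is globally generated on $Y_i$. We show that every non-zero $\sigma\in H^0(Y_i,M)$ extends holomorphically to a neighborhood of $Y_i$. The sheaves $\QQ_k$ now refer to $Y_i\subset X_i$.

\subsubsection{Construction of the formal extension}

On the cosets, $M$ is numerically trivial and globally generated, hence trivial. A general coset avoids $\operatorname{Supp}B_{Y_i}$ and the singular locus of $Y_i$. By \eqref{eq:Qk} and (N), for $k\geq1$ the sheaf $\QQ_k$ restricts on it to a non-trivial element of $\Pic^0(A')$.

The pull-back of $\QQ_k\otimes M$ to $V\times A$ is the exterior product of a sheaf on $V$ and a line bundle on $A$. This line bundle has no cohomology on any fiber of $A\to A/A'$. By the K\"unneth formula,
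\[
H^q(Y_i,\QQ_k\otimes M)=0\qquad(q\geq0,\ k\geq1).
\]
So $\sigma$ extends uniquely to a formal section $\widehat s$ of $M$.

\subsubsection{Convergence on the last model}

Let $i=l$. The morphism $f$ contracts the cosets, so the components of $Y_\tau$ are covered by cosets. By (N), their normal bundles are not torsion. By \eqref{eq:fiber} and Proposition \ref{prop:conv}, the restriction of $\widehat s$ to $X_\tau$ converges for general $\tau$. Lemma \ref{lem:izumi} $(ii)$ shows that $\widehat s$ converges.

\subsubsection{Convergence on the other models}

Let $i<l$. Here $Y_i$ may have no positivity, and we compare $\widehat s$ with convergent sections which come from $X_l$.

Choose $s\in(t_l,c)$, and take $m$ divisible enough for $t$, $s$ and $c$. By the case $i=l$, there are holomorphic sections of $\OO_{X_l}(m(L_l-sY_l))\otimes\widetilde{P'}$ near $Y_l$ which generate it along $Y_l$, for some $P'\in\Pic^0(Y_l)$. Pull them back to $W$ and multiply them by the canonical section of $mE_{i,s}$. Since $D_i\leq D_l$, the products are defined near $p_i^{-1}(Y_i)$. As $X_i$ has rational singularities, $R^1p_{i*}\mathbb{R}=0$, and so the flat bundle descends to a neighborhood of $Y_i$. By \eqref{eq:E}, we obtain holomorphic sections $u_1,\dots,u_p$ of a unitary flat twist of $\OO_{X_i}(m(L_i-sY_i))$ near $Y_i$. In the same way, a general section of $m\Lambda_c$ gives a section $u_0$ of $\OO_{X_i}(m(L_i-cY_i))$. We may assume that no $u_j$ vanishes identically on $Y_i$.

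Choose $t'\in(t_i,t_{i+1})$, and let $g\colon Y_i\to Z$ be the contraction which Theorem \ref{thm:klt} associates with $(L_i-t'Y_i)|_{Y_i}$. Its fibers are unions of cosets, and $L_i$ and $Y_i$ are numerically trivial on them. So $\sigma,u_0,\dots,u_p$ have no zeros on a general fiber $F$, and the ratios $u_j/u_1$ $(j\geq1)$ restrict on $Y_i$ to rational functions from $Z$. By \eqref{eq:nu}, these functions generate a field of transcendence degree
\[
\nu(\Lambda_s|_{\overline Y})\geq\nu(\Lambda_{t'}|_{\overline Y})=\dim Z.
\]
Hence they include local coordinates of $Z$ at the general point $g(F)$. Consequently, every holomorphic function on a neighborhood of $F$ in $Y_i$ extends to a neighborhood of $F$ in $X_i$.

Write $t=\theta s+(1-\theta)c$, choose an integer $d>0$ with $d\theta\in\Z$, and put
\[
\widehat h:=\widehat s^{\,d}\,u_1^{-d\theta}\,u_0^{-d(1-\theta)} .
\]
Near $F$, this is a formal section of a unitary flat line bundle. It has no zero on the compact connected variety $F$. So the flat bundle is trivial near $F$, and $\widehat h$ is a formal function. Let $h$ be a holomorphic extension of $\widehat h|_{Y_i}$.

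If $\widehat h\neq h$, the leading term of $\widehat h-h$ is a non-zero section of some $\QQ_k$, $k\geq1$, over the preimage of a small ball in $Z$. This is impossible, since such a section vanishes on every general coset. Therefore $\widehat h=h$, and $\widehat s$ converges near the points of $F$. By Lemma \ref{lem:izumi} $(i)$, it converges.

\subsection{End of the proof}

In case (N), Lemma \ref{lem:pf} $(iii)$ now shows that $L_i-t_iY_i$ is piecewise flat along $Y_i$ for every $i$. The divisor $\Lambda_{t_{l+1}}=\Lambda_c$ is semi-ample, hence piecewise flat. If $\Lambda_{t_{i+1}}$ is piecewise flat, then so is $L_i-t_{i+1}Y_i$ by Lemma \ref{lem:pf} $(ii)$. By Lemma \ref{lem:pf} $(iv)$, the same then holds for $L_i-t_iY_i$ and for its pull-back $\Lambda_{t_i}$. By descending induction, $\Lambda_0$ is piecewise flat. \qed

\section{Examples and proof of Theorem \ref{thm:main} and Corollary \ref{cor:ricci}}

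\subsection{Some examples}

\begin{example}
Let $Y$ be a smooth anti-canonical divisor of a projective manifold. If we blow up a smooth hypersurface of $Y$, the strict transform of $Y$ is again a smooth anti-canonical divisor. After any number of such blow-ups, every nef line bundle is semi-positive. For a plane cubic, nine points give the surfaces of \cite{CFSTZ} and twelve points give Zariski's example. One may equally start from a quartic surface in $\PP^3$, or from any Fano manifold with a smooth anti-canonical divisor.
\end{example}

\begin{example}
Let $X$ be a projective manifold with $-K_X\sim rL$, $r\geq2$. Assume that $r$ members of $|L|$ meet transversally along a submanifold $C$. Take general members $H_1,\dots,H_k$ of their span, with $k>r$, and put $\Delta:=\frac rk\sum H_j$. The crepant pull-back of $(X,\Delta)$ to the blow-up along $C$ is plt. Hence $K_X^{-1}$ is semi-positive as soon as $L|_C$ is nef. The case where $L|_C$ is flat and $(C,X)$ is of infinite type is contained in \cite{KT}. It includes the blow-ups of del Pezzo manifolds in \cite[\S6.1]{K3}.
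\end{example}

\subsection{Proof of Theorem \ref{thm:main}}

Take a $\mathbb{Q}$-factorial dlt modification $\pi\colon(X',\Delta')\to(X,\Delta)$. If two components of $\lfloor\Delta'\rfloor$ met, repeated blow-ups of intersections would give infinitely many lc places. So $(X',\Delta')$ is a plt Calabi--Yau pair. If $L$ is nef, then $\pi^*L$ is piecewise flat by Theorem \ref{thm:general}. By Lemma \ref{lem:pf} $(ii)$ and $(i)$, $L$ is semi-positive. \qed

\subsection{Proof of Corollary \ref{cor:ricci}}

A smooth member of $|-K_X|$ defines a plt Calabi--Yau pair, so $(i)$ implies $(ii)$ by Theorem \ref{thm:main}. By Yau's theorem \cite{Y}, a semi-positive form in $c_1(X)$ is the Ricci form of a metric in any given K\"ahler class. Thus $(ii)$ implies $(iii)$. Integrating the Ricci form over curves shows that $(iii)$ implies $(i)$. \qed

\begin{thebibliography}{CFSTZ}

\bibitem[Am]{Am} F. Ambro, The moduli b-divisor of an lc-trivial fibration, Compos. Math. 141 (2005).

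\bibitem[Ar]{Ar} V. I. Arnol'd, Bifurcations of invariant manifolds of differential equations and normal forms in neighborhoods of elliptic curves, Funct. Anal. Appl. 10 (1976).

\bibitem[B]{B} M. Brunella, On K\"ahler surfaces with semipositive Ricci curvature, Riv. Mat. Univ. Parma 1 (2010).

\bibitem[CFSTZ]{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti and J. Zhang, Compact K\"ahler surfaces with semipositive anticanonical bundle, arXiv:2609.26716.

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).

\bibitem[D]{D} J.-P. Demailly, Complex analytic and differential geometry, online book, 2012.

\bibitem[DPS1]{DPS1} J.-P. Demailly, T. Peternell and M. Schneider, Compact complex manifolds with numerically effective tangent bundles, J. Algebraic Geom. 3 (1994).

\bibitem[DPS2]{DPS2} J.-P. Demailly, T. Peternell and M. Schneider, Compact K\"ahler manifolds with Hermitian semipositive anticanonical bundle, Compositio Math. 101 (1996).

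\bibitem[Fk]{Fk} A. Fujiki, On the blowing down of analytic spaces, Publ. Res. Inst. Math. Sci. 10 (1975).

\bibitem[Fn]{Fn} O. Fujino, Basepoint-free theorems: saturation, b-divisors, and canonical bundle formula, Algebra Number Theory 6 (2012).

\bibitem[HL]{HL} J. Han and Z. Li, Weak Zariski decompositions and log terminal models for generalized pairs, Math. Z. 302 (2022).

\bibitem[H]{H} R. Hartshorne, Cohomological dimension of algebraic varieties, Ann. of Math. 88 (1968).

\bibitem[I]{I} S. Izumi, Convergence of formal morphisms of completions of complex spaces, J. Math. Soc. Japan 51 (1999).

\bibitem[K1]{K1} T. Koike, On minimal singular metrics of certain class of line bundles whose section ring is not finitely generated, arXiv:1312.6402.

\bibitem[K2]{K2} T. Koike, Ueda theory for compact curves with nodes, Indiana Univ. Math. J. 66 (2017).

\bibitem[K3]{K3} T. Koike, Hermitian metrics on the anti-canonical bundle of the blow-up of the projective plane at nine points, arXiv:1909.06827.

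\bibitem[KT]{KT} T. Koike and M. Takakura, Ueda-type linearization of global complete intersections in compact K\"ahler manifolds, arXiv:2612.34962.

\bibitem[Ko]{Ko} J. Koll\'ar, Higher direct images of dualizing sheaves I, II, Ann. of Math. 123, 124 (1986).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998.

\bibitem[LP]{LP} V. Lazi\'c and T. Peternell, On generalised abundance, I, Publ. Res. Inst. Math. Sci. 56 (2020).

\bibitem[M]{M} Y. Miyaoka, Abundance conjecture for 3-folds: case $\nu=1$, Compositio Math. 68 (1988).

\bibitem[Na]{Na} N. Nakayama, Zariski-decomposition and abundance, MSJ Memoirs 14, 2004.

\bibitem[Ne]{Ne} A. Neeman, Ueda theory: theorems and problems, Mem. Amer. Math. Soc. 81 (1989), no. 415.

\bibitem[O1]{O1} OpenAI, Numerical semiampleness of nef adjoint divisors, preprint, 2026, github.com/openai/math.

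\bibitem[O2]{O2} OpenAI, Minimal models and Mori fibre spaces for generalized log canonical $\mathbb{Q}$-pairs, preprint, 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, Lifting sections from the reduced support of an adjoint, preprint, 2026, github.com/openai/math.

\bibitem[S]{S} Y.-T. Siu, Every Stein subvariety admits a Stein neighborhood, Invent. Math. 38 (1976).

\bibitem[TX]{TX} N. Tsakanikas and L. Xie, Remarks on the existence of minimal models of log canonical generalized pairs, arXiv:2301.09186.

\bibitem[U]{U} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ. 22 (1983).

\bibitem[Y]{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
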